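\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\nsw}{NSW}
\DeclareMathOperator{\opt}{OPT}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title{Approximating Nash Social Welfare by an Ascending Auction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We revisit the problem of dividing indivisible items among weighted agents so as to maximize the Nash social welfare. Garg, Husi\'c, and V\'egh gave a $256\gamma^3$-approximation for Rado valuations and a $16\gamma$-approximation for additive valuations, where $\gamma$ bounds the ratio between the weights. Later proofs of their theorem rely on a matching and rematching argument, or on rounding a configuration LP.

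We give a short proof that uses neither. The algorithm is one loop, in which an agent below her target value either bids on an item or lowers her target. The analysis adds up two invariants on the prices. It yields a deterministic $(2+\eps)$-approximation for all monotone submodular valuations and arbitrary weights. The best previous factor we know of is $3.56+\eps$, even for equal weights.
\end{abstract}

\section{Introduction}

When goods are divided among several agents, maximizing the total value may leave someone with nothing, and maximizing the smallest value may waste most of the total. The Nash social welfare (NSW) is the standard compromise between these two aims.

An instance of the NSW problem has a set $\G$ of $m$ indivisible items and a set $\A$ of $n$ agents. Agent $i$ has a valuation $v_i:2^\G\to\R_+$ and a weight $w_i>0$, normalized so that $\sum_i w_i=1$. An \emph{allocation} is a family $B=(B_i)_{i\in\A}$ of disjoint sets of items, and we wish to maximize
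\[
\nsw(B):=\prod_{i\in\A}v_i(B_i)^{w_i}\,.
\]
The maximum is denoted by $\opt$. Our valuations are monotone, so leftover items can be handed out arbitrarily to obtain a partition. The problem is \emph{symmetric} if the weights are equal, and \emph{asymmetric} in general.

\paragraph{Computational complexity}
Cole and Gkatzelis~\cite{CG} found the first constant-factor approximation for the symmetric additive case. For submodular valuations, it is NP-hard to beat the factor $e/(e-1)$~\cite{GKK}. Garg, Husi\'c, and V\'egh~\cite{GHV} obtained a constant factor for \emph{Rado valuations}, a subclass of the submodular ones, when the weights are within a constant ratio. Their proof has five phases and involves solving, sparsifying, and rounding a convex program with exponentially many constraints. Li and Vondr\'ak~\cite{LV} extended the method to symmetric submodular instances.

The simplest earlier proof of the theorem of~\cite{GHV} that we know of is due to Garg, Husi\'c, Li, V\'egh, and Vondr\'ak~\cite{GHLVV}. It reserves $n$ items by a maximum weight matching, distributes the others by local search, and then rematches the reserved items. Factors independent of the weights were later obtained from the configuration LP, for additive~\cite{FL} and then for submodular valuations~\cite{FHLZ,BFHLZ}.

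\paragraph{Our contributions}
We prove the following theorem from first principles.

\begin{theorem}[Main]\label{thm:main}
For every $\eps>0$, the asymmetric NSW problem with monotone submodular valuations has a deterministic $(2+\eps)$-approximation algorithm. It accesses the valuations by value queries, and its running time is polynomial in the input size and $1/\eps$.
\end{theorem}

Additive and Rado valuations are monotone and submodular, and can be evaluated in polynomial time (Lemma~\ref{lem:rado}). Taking $\eps=1$ therefore gives the factor $3$ for both classes, whatever the weights. This implies the main theorem of~\cite{GHV} and its symmetric version.

\begin{corollary}[{\cite[Theorems 1.1 and 1.2]{GHV}}]
Let $\gamma\ge2$, and suppose that the weights lie in $[1,\gamma-1]$ before normalization. In polynomial time, the NSW problem can be approximated within $256\gamma^3$ for Rado valuations and within $16\gamma$ for additive valuations. Symmetric instances with Rado valuations can be approximated within $256e^{3/e}$.
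\end{corollary}

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
 & \textbf{Valuations} & \textbf{Symmetric} & \textbf{Asymmetric} & \textbf{Method}\\ \hline\hline
\cite{GHV} & Rado & $772$ & $256\gamma^3$ & matching, convex program, rematching\\ \hline
\cite{GHLVV} & Submodular & $4+\eps$ & $e(nw_{\max}+2+\eps)$ & matching, local search, rematching\\ \hline
\cite{BFHLZ} & Submodular & $3.56+\eps$ & $3.56+\eps$ & configuration LP, rounding\\ \hline
Here & Submodular & $2+\eps$ & $2+\eps$ & ascending auction\\ \hline
\end{tabular}
\caption{The closest earlier results.}
\end{table}

\subsection{Main ideas}

Maximizing $\ln\nsw$ means maximizing the sum of the functions $w_i\ln v_i$. One would like to run an ascending auction on these functions, but they equal $-\infty$ on the empty set. We give each agent a \emph{target} $t_i$, replace the logarithm below $2t_i$ by its tangent line, and shift the result so that it vanishes at zero. This produces a nonnegative submodular \emph{bidding function} $f_i$. An agent who is short of her target takes any item whose marginal $f_i$-value exceeds its price by a small increment. If there is no such item, she lowers her target.

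Two properties hold throughout. First, no agent pays more than the $f_i$-value of her bundle. Second, every set worth much more than $t_i$ to agent $i$ is expensive, since otherwise she would not have lowered her target. The two kinds of steps do not interfere: a lower target increases $f_i$ and so preserves the first property, and a higher price preserves the second. The first property bounds the total price from above in terms of our allocation, and the second bounds it from below in terms of an optimal one. When we compare the two bounds, the targets cancel.

The proofs in \cite{GHV,LV,GHLVV} set aside $n$ valuable items. They then need an alternating path argument to reassign these items, and a further estimate for agents who receive several of them in the optimum. In the auction, a valuable item simply reaches the logarithmic part of $f_i$ and is treated like any other. Thus, compared with~\cite{GHLVV}, both matchings, the rematching lemma, and that further estimate disappear. What remains is one pricing argument, comparable to the one used there for the local search phase alone.

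\subsection{Further related work}

\paragraph{Ascending auctions}
Raising the price of a contested item by a fixed increment is classical~\cite{KC,Bertsekas}. For the sum of submodular valuations, the factor $2$ argument by marginal values appears in Lehmann, Lehmann, and Nisan~\cite{LLN}. Fu, Kleinberg, and Lavi~\cite{FKL} obtain this factor through ascending prices and conditional equilibria; see also~\cite{DFK}. Our bidding step and our two uses of submodularity follow this line of work. The new element is to combine them with bidding functions that change with the targets.

\paragraph{Nash social welfare}
Rising prices have been used for additive and closely related valuations~\cite{CG,BKV,GHVauction}. Barman, Bhaskar, Krishna, and Sundaram~\cite{BBKS} geometrically lower an estimate for each unsatisfied agent in their $O(n)$-approximation for subadditive valuations. Up to scaling, the function $\phi$ of Section~\ref{sec:phi} occurs in the convex program of Feng, Hu, and Li~\cite{FHL} for additive valuations, where it is applied to the values of single items. For additive valuations, factors below $2$ are known~\cite{BKV,FL}.

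\paragraph{Organization of the paper}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:overview} describes the auction, states the lemmas, and derives Theorem~\ref{thm:main}. The three deferred proofs are in Section~\ref{sec:analysis}. Section~\ref{sec:rado} verifies the standard facts on Rado valuations, and Section~\ref{sec:concl} concludes.

\section{Preliminaries}\label{sec:prelim}

We write $S+j$ for $S\cup\{j\}$ and $S-j$ for $S\setminus\{j\}$. For a set function $f$ let $f(j\mid S):=f(S+j)-f(S)$, and for a vector $p$ let $p(S):=\sum_{j\in S}p_j$.

\subsection{Valuation functions}

A function $v:2^\G\to\R_+$ with $v(\emptyset)=0$ is \emph{monotone submodular} if $0\le v(j\mid T)\le v(j\mid S)$ whenever $S\subseteq T$ and $j\notin T$. Adding items one at a time shows that such a function satisfies
\begin{equation}\label{eq:submod}
v(T)\le v(S\cup T)\le v(S)+\sum_{j\in T\setminus S}v(j\mid S)\qquad\forall S,T\subseteq\G\,.
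\end{equation}

We assume that the valuations take integer values. For additive and Rado valuations with rational data this is achieved by scaling, which does not affect approximation factors. Let $V:=\max\{2,\max_i v_i(\G)\}$. The input size consists of $n$, $m$, $\log V$, and the encoding length of the rational weights. By integrality, either $\opt=0$ or $\opt\ge1$.

\begin{definition}[\cite{GHV}]\label{def:rado}
Let $(\G,U;E)$ be a bipartite graph with edge costs $c$, and let $\M$ be a matroid on $U$, given by its rank oracle $r$. The associated \emph{Rado valuation} assigns to $S\subseteq\G$ the largest cost of a matching whose ends in $\G$ lie in $S$ and whose ends in $U$ are independent in $\M$.
\end{definition}

Additive valuations arise when $E$ is a perfect matching and $\M$ is free. The next lemma is well known (see~\cite{Murota}), and is not used in the proof of Theorem~\ref{thm:main}. We include a proof in Section~\ref{sec:rado}.

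\begin{lemma}\label{lem:rado}
Rado valuations are monotone submodular and can be evaluated in polynomial time.
\end{lemma}

\subsection{A linearized logarithm}\label{sec:phi}

Let $\phi(x):=x/2$ for $0\le x\le2$ and $\phi(x):=1+\ln(x/2)$ for $x\ge2$. As $\phi'(x)=\min\{1/2,1/x\}$, the function $\phi$ is increasing and concave. The difference $\phi(x)-\ln x$ is nonincreasing, equals $1/2$ at $x=1$, and equals $1-\ln2$ for $x\ge2$. Hence
\begin{equation}\label{eq:phi}
1+\ln\frac x2\ \le\ \phi(x)\ \le\ \frac12+\ln\max\{1,x\}\qquad\forall x\ge0\,,
\end{equation}
where $\ln0=-\infty$.

If $v$ is monotone submodular and $t>0$, then $S\mapsto\phi(v(S)/t)$ is monotone submodular too. Indeed, the marginal value of $j$ at $S$ is the increase of $\phi$ over an interval that starts at $v(S)/t$ and has length $v(j\mid S)/t$. Enlarging $S$ moves the start to the right and shortens the interval, and neither change makes the increase larger.

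\section{Overview of the approach}\label{sec:overview}

\subsection{The auction}

Fix $0<\eps\le1/2$ and let $\delta:=\eps/(2m)$. The auction maintains an allocation $B$, a price $p_j$ for every item, and a target $t_i>0$ for every agent. The bidding function of agent $i$ is
\[
f_i(S):=w_i\,\phi\!\left(\frac{v_i(S)}{t_i}\right),
\]
always taken with the current target. It is monotone submodular, and $f_i(\emptyset)=0$.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
Start with $B_i=\emptyset$ and $t_i=V$ for all agents, and $p_j=0$ for all items.

\smallskip
While some agent $i$ has $v_i(B_i)<t_i$, pick such an agent and perform one step:
\begin{description}
\item[Bid.] If some item $j\notin B_i$ has $f_i(j\mid B_i)\ge p_j+\delta$, then take $j$ from its owner (if any), add it to $B_i$, and increase $p_j$ by $\delta$.
\item[Concede.] Otherwise, divide $t_i$ by $1+\eps$.
\end{description}
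Return $B$.
\end{minipage}}
\end{center}

To allow for rounding errors, the analysis permits agent $i$ to concede whenever $v_i(B_i)<t_i$ and
\begin{equation}\label{eq:concede}
f_i(j\mid B_i)\le p_j+2\delta\qquad\forall j\notin B_i\,.
\end{equation}

\subsection{The approximation guarantee}

The following two invariants hold at the start and after every step. They are proved in Section~\ref{sec:invariants}.

\begin{lemma}[Owned sets are cheap]\label{lem:cheap}
For every agent $i$ and every $T\subseteq B_i$, we have $p(T)\le f_i(T)$.
\end{lemma}

\begin{lemma}[Valuable sets are expensive]\label{lem:expensive}
For every agent $i$ and every $T\subseteq\G$, we have
\[
p(T)+2\delta|T|\ \ge\ w_i\left(\frac12-\eps+\ln\frac{v_i(T)}{2t_i}\right).
\]
\end{lemma}

Summing them over the agents bounds the optimum.

\begin{lemma}\label{lem:opt}
Let $u_i:=\max\{t_i,v_i(B_i)\}$. Throughout the auction, $\opt\le2e^{2\eps}\prod_{i}u_i^{w_i}$.
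\end{lemma}

\begin{proof}
We may assume that $\opt>0$. Every item of positive price has an owner. By Lemma~\ref{lem:cheap} and the upper bound in~\eqref{eq:phi},
\[
p(\G)=\sum_i p(B_i)\le\sum_i f_i(B_i)\le\frac12+\sum_i w_i\ln\frac{u_i}{t_i}\,.
\]
Let $(O_i)_{i\in\A}$ be an optimal allocation. By Lemma~\ref{lem:expensive} and $2\delta\sum_i|O_i|\le\eps$,
\[
p(\G)\ge\sum_i p(O_i)\ge\frac12-2\eps+\sum_i w_i\ln\frac{v_i(O_i)}{2t_i}\,.
\]
Together, these give $\ln\opt\le\ln2+2\eps+\sum_i w_i\ln u_i$.
\end{proof}

When the auction stops, $u_i=v_i(B_i)$ for all $i$, and so $B$ is a $2e^{2\eps}$-approximation. Lemma~\ref{lem:opt} also prevents the targets from falling too far. In Section~\ref{sec:steps} we deduce the following bound from this.

\begin{lemma}\label{lem:steps}
If $\opt>0$, then the auction stops after at most
$\frac{3\ln(6V)}{\eps}\bigl(m^2+\sum_i\frac1{w_i}\bigr)$ steps.
\end{lemma}

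It remains to deal with very small weights, a zero optimum, and finite precision.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to achieve the factor $2e^{4\eps}$ when $1/\eps\ge2$ is an integer. Let $\eta:=\eps/\lceil\log_2V\rceil$, and run the auction with the weights $w_i':=(1-\eta)w_i+\eta/n$. As $\sum_i1/w_i'\le n^2/\eta$, the bound in Lemma~\ref{lem:steps} is polynomial. If the auction exceeds this bound, then every allocation leaves some agent with value zero, and we return any allocation.

Otherwise we obtain an allocation with positive values that is a $2e^{2\eps}$-approximation for $w'$. In any allocation with positive values, all the numbers $\ln v_i(B_i)$ lie in $[0,\ln V]$. Hence exchanging $w$ and $w'$ alters its $\ln\nsw$ by at most $\eta\ln V\le\eps$. Applying this to the output and to an optimal allocation for $w$ gives the factor $2e^{4\eps}$ for $w$.

Prices have the form $k\delta$ and targets the form $V(1+\eps)^{-k}$, with $k$ at most the number of steps. They are thus rationals of polynomial size, and we can estimate each $f_i(j\mid B_i)$ within $\delta/2$ in polynomial time. We bid on an item if its estimate is at least $p_j+3\delta/2$, and concede if there is no such item. Every bid then satisfies $f_i(j\mid B_i)\ge p_j+\delta$, and every concession satisfies~\eqref{eq:concede}.
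\end{proof}

\section{Analysis of the auction}\label{sec:analysis}

\subsection{The two invariants}\label{sec:invariants}

\begin{proof}[Proof of Lemma~\ref{lem:cheap}]
Initially all bundles are empty. A concession changes no price or bundle, and can only increase $f_i$. Suppose that agent $i$ bids on item $j$. No other bundle grows and no other price changes, so we only need to check the sets $S+j$ for agent $i$, where $S$ is a subset of her old bundle $B_i$. In terms of the old prices, the new price of such a set is
\[
p(S)+p_j+\delta\ \le\ f_i(S)+f_i(j\mid B_i)\ \le\ f_i(S)+f_i(j\mid S)\ =\ f_i(S+j)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expensive}]
Initially $v_i(T)\le t_i$, and the right-hand side is negative because $\ln2>1/2$. Prices never fall, so we only need to check a concession by agent $i$. Just before it, $v_i(B_i)<t_i$, and thus $f_i(B_i)\le w_i/2$. The lower bound in~\eqref{eq:phi}, inequality~\eqref{eq:submod} for $f_i$, and~\eqref{eq:concede} give
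\[
w_i\left(1+\ln\frac{v_i(T)}{2t_i}\right)\le f_i(T)\le f_i(B_i)+\sum_{j\in T\setminus B_i}f_i(j\mid B_i)\le\frac{w_i}2+p(T)+2\delta|T|\,.
\]
So the inequality of the lemma holds for the old target with $w_i\eps$ to spare. The concession increases its right-hand side by $w_i\ln(1+\eps)\le w_i\eps$.
\end{proof}

\subsection{The number of steps}\label{sec:steps}

\begin{proof}[Proof of Lemma~\ref{lem:steps}]
Let $L:=\ln(6V)\ge1$. When agent $i$ is picked, we have $u_i=t_i$, and $u_k\le V$ for every agent $k$. Lemma~\ref{lem:opt} gives $1\le\opt\le6V(t_i/V)^{w_i}$, that is,
\begin{equation}\label{eq:target}
w_i\ln(V/t_i)\le L\,.
\end{equation}
The quantity $\ln(V/t_i)$ starts at zero and grows by $\ln(1+\eps)\ge\eps/2$ with each concession of $i$. Hence she concedes at most $1+2L/(\eps w_i)\le3L/(\eps w_i)$ times.

After a bid by agent $i$, the price of the item is at most $f_i(\G)\le w_i\phi(V/t_i)\le1/2+L$, by \eqref{eq:phi} and~\eqref{eq:target}. Each bid raises a price by $\delta$, so there are at most $m(1/2+L)/\delta\le3Lm^2/\eps$ bids.
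\end{proof}

\section{Rado valuations are submodular}\label{sec:rado}

We use two classical results on matroid intersection~\cite[Chapter 41]{Schrijver}. A maximum cost common independent set of two matroids can be found in polynomial time. Further, by Edmonds' theorem, the convex hull of the common independent sets is the intersection of the two independent set polytopes.

\begin{proof}[Proof of Lemma~\ref{lem:rado}]
Monotonicity is clear. The matchings in Definition~\ref{def:rado} are the common independent sets of two matroids on the edges incident to $S$. One requires distinct ends in $S$, and the other requires distinct ends in $U$ that form an independent set of $\M$. Thus $v(S)$ can be computed in polynomial time.

By Edmonds' theorem, $v(S)$ is the maximum of $\sum c_{jk}z_{jk}$ over $z\ge0$ on these edges and $x$ in the independent set polytope of $\M$, subject to $\sum_kz_{jk}\le1$ for $j\in S$ and $\sum_jz_{jk}\le x_k$ for $k\in U$. Dualizing the last constraints gives
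\[
v(S)=\min_{y\in\R_+^U}\Bigl(\hat r(y)+\sum_{j\in S}a_j(y)\Bigr),\qquad
a_j(y):=\max\bigl(\{0\}\cup\{c_{jk}-y_k:(j,k)\in E\}\bigr),
\]
where $\hat r(y)$ is the largest $y$-weight of an independent set of $\M$. By the greedy algorithm, $\hat r(y)=\int_0^\infty r(\{k:y_k>\theta\})\,d\theta$.

Let $y$ and $y'$ attain the minimum for $S$ and $T$. Use their coordinatewise maximum $y\vee y'$ for $S\cup T$ and their minimum $y\wedge y'$ for $S\cap T$. Submodularity of $r$ gives $\hat r(y\vee y')+\hat r(y\wedge y')\le\hat r(y)+\hat r(y')$. Moreover,
\[
a_j(y\vee y')\le\min\{a_j(y),a_j(y')\}\qquad\text{and}\qquad a_j(y\wedge y')=\max\{a_j(y),a_j(y')\}\,.
\]
Summing, we obtain $v(S\cup T)+v(S\cap T)\le v(S)+v(T)$, which is equivalent to submodularity.
\end{proof}

\section{Conclusions and future work}\label{sec:concl}

An ascending auction with falling targets approximates the Nash social welfare within $2+\eps$ for submodular valuations, and in particular for Rado valuations, with no restriction on the weights. We leave two questions open. The first is to close the gap between $2$ and the hardness bound $e/(e-1)$ for submodular valuations. The second concerns the running time. As in the algorithm of~\cite{GHV} for Rado valuations, our number of steps depends on the bit length of the values, whereas in~\cite{GHLVV} it is polynomial in $n$, $m$, and $1/\eps$ alone. We do not know whether the auction can be modified to have this stronger property.

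\end{document}
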